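\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Heis}{\mathbb{H}}
\newcommand{\vt}{\vartheta}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Orientation in the Heisenberg group]{The horizontal Jacobian of a bi-Lipschitz map of the Heisenberg group can change sign}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a compactly supported bi-Lipschitz homeomorphism of the first Heisenberg group that agrees with an anticonformal reflection on a ball. Thus a quasiconformal map need neither preserve nor reverse orientation in the sense of Kor\'anyi and Reimann. The region where the horizontal Jacobian is negative can be any open set, up to measure zero, with a universal bi-Lipschitz constant. It follows that solutions of the Beltrami system with uniformly bounded dilatation can converge to an anticonformal map. We also show that coorientability of a contact structure is not a bi-Lipschitz invariant of its Carnot--Carath\'eodory metric.
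\end{abstract}

\maketitle

\section{Introduction}

A quasiconformal map of a plane domain has either positive Jacobian almost everywhere or negative Jacobian almost everywhere. After a reflection if necessary, it therefore solves a Beltrami equation. In this paper we show that the analogous dichotomy fails in the Heisenberg group, even for bi-Lipschitz maps.

We regard the first Heisenberg group $\Heis$ as $\R^3$ with the contact form $\alpha=dz-y\,dx$. Its Carnot--Carath\'eodory distance is defined by the metric $dx^2+dy^2$ on $\xi=\ker\alpha$. By Pansu's theorem \cite{Pansu}, a bi-Lipschitz or quasiconformal map $f$ has a horizontal differential almost everywhere. The determinant $\lambda_f$ of this $2\times2$ matrix is the \emph{horizontal Jacobian}. If $f$ is smooth then $f^*\alpha=\lambda_f\alpha$, so the sign of $\lambda_f$ tells whether $f$ preserves the coorientation of $\xi$. The isometry
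\[
\iota(x,y,z)=(x,-y,-z),
\]
which is complex conjugation in the usual complex coordinates, has $\lambda_\iota=-1$.

Kor\'anyi and Reimann \cite{KR85,KR95} developed the theory of quasiconformal maps of $\Heis$. They characterized those with $\lambda_f>0$ almost everywhere by a Beltrami system \cite[Theorem~C]{KR95}; see also the survey \cite{Platis}. A map is now said to preserve or to change \emph{KR-orientation} according as $\lambda_f$ is almost everywhere positive or almost everywhere negative \cite[Definition~4]{IV}. Must one of the two cases occur? The degree argument that works in the plane says nothing here, because the full Jacobian is $\lambda_f^2$. To our knowledge the question has remained open, and we answer it in the negative.

\begin{theorem}\label{thm:main}
There is a compactly supported bi-Lipschitz homeomorphism of $\Heis$ that coincides with $\iota$ on the unit ball. In particular, its horizontal Jacobian is $-1$ on one open set and $+1$ on another.
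\end{theorem}

So the metric definition of quasiconformality is strictly more general than the definition by the Beltrami system, even if one allows composition with $\iota$.

A natural point of comparison is the work of Kleiner, M\"uller and Xie \cite{KMX}. The group of graded automorphisms of a Carnot group is disconnected, and a basic step in their rigidity theorems is to show that the Pansu differential cannot jump between certain of its components. For instance, a quasiconformal map cannot switch between preserving and exchanging the factors of $\Heis\times\Heis$. On a complex Heisenberg group its differential cannot switch between being complex linear and antilinear. Theorem~\ref{thm:main} shows that there is no such principle for the two components belonging to $\Heis$ itself.

The standard sources of examples cannot exhibit this behavior. Flows of contact vector fields \cite{KR95} give maps with $\lambda_f>0$, and lifts of area preserving maps of the plane \cite{CT} have constant $\lambda_f$. The closest earlier example we know is due to Kleiner, M\"uller, Sz\'ekelyhidi and Xie \cite[Corollary~1.14]{KMSX}. It is a bi-Lipschitz map of $\Heis$ whose horizontal differential is split but oscillates, and it is also a lift from the plane.

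The change of sign can be placed wherever one likes, at a fixed cost.

\begin{theorem}\label{thm:open}
There is a constant $\Lambda$ with the following property. For every open set $\Omega\subset\Heis$ and every $\varepsilon>0$ there is a $\Lambda$-bi-Lipschitz homeomorphism $f$ of $\Heis$ such that
\begin{enumerate}
\item $f$ is the identity outside $\Omega$ and moves each point by less than $\varepsilon$, and
\item on an open subset of full measure in $\Omega$, the map $f$ is smooth and $\lambda_f<0$.
\end{enumerate}
\end{theorem}

As a result, KR-orientation is unstable even among the maps for which it is defined.

\begin{corollary}\label{cor:limit}
There are $\Lambda$-bi-Lipschitz homeomorphisms $f_k$ of $\Heis$, with $\lambda_{f_k}>0$ almost everywhere, that converge uniformly to $\iota$. Their Beltrami coefficients satisfy $|\mu_k|\le(\Lambda^2-1)/(\Lambda^2+1)$. Moreover, $\iota$ is joined to the identity by a path of uniformly bi-Lipschitz homeomorphisms that is continuous for locally uniform convergence.
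\end{corollary}

On a closed contact manifold, all the Carnot--Carath\'eodory distances are bi-Lipschitz equivalent. One may therefore ask which features of the contact structure they remember. Our construction shows that they forget the first Stiefel--Whitney class.

\begin{theorem}\label{thm:torus}
The $3$--torus with the contact structure $\ker(\cos y\,dz-\sin y\,dx)$ is bi-Lipschitz homeomorphic to the $3$--torus with a contact structure that is not coorientable.
\end{theorem}

Our approach is through convex surfaces in contact topology. Near a convex torus there is a contactomorphism, the half-turn, that is smoothly isotopic to the identity and reverses coorientation. We want to interpolate between the half-turn and the identity across a thickened torus, which we call a wall. We first extend the half-turn smoothly over a region whose other boundary components carry much thinner walls. This region is essentially the space of contact elements of a pair of pants, and the extension is its antipodal map. We then repeat the process in the thin walls. The main difficulty is to keep the distortion bounded through infinitely many generations, and for this we correct the metric by a corrugation at each step.

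Several ingredients have familiar ancestors. The passage between contact structures tangent and transverse to a circle fibration comes from Giroux \cite{Giroux01}, and the thin solid tori in our construction are close in spirit to the non-thickenable tori of Etnyre and Honda \cite{EH}. Iterated replacement in nested solid tori is used in \cite{FS,Semmes}. The corrugation is in the style of Nash and Kuiper \cite{Nash,Kuiper}. The proofs themselves use only Gray's theorem and elementary contact geometry, for which we refer to \cite{Geiges}, and basic facts about convex surfaces.

\medskip
\noindent{\em Outline:} Section~\ref{S:walls} introduces half-turns and walls and states Theorem~\ref{thm:wall}, from which everything else follows. Section~\ref{S:model} builds the model used to subdivide a wall. Section~\ref{S:subdiv} places it inside a given wall and controls the metric. Section~\ref{S:iterate} carries out the iteration, and Section~\ref{S:proofs} deduces the results above.

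\section{Half-turns and walls}\label{S:walls}

In this section we collect the contact topology that we need. We write $S^1=\R/2\pi\Z$. A \emph{metric} on a contact manifold always means a smooth inner product on the contact planes.

\subsection{Convex collars}
For a $1$--form $\beta$ and a function $u$ on an oriented surface $F$, set
\[
D_\beta u=u\,d\beta+\beta\wedge du .
\]
The form $\alpha=\beta_t+u_t\,dt$ on $F\times\R$ satisfies
\begin{equation}\label{eq:contact}
\alpha\wedge d\alpha=\bigl(D_{\beta_t}u_t+\dot\beta_t\wedge\beta_t\bigr)\wedge dt .
\end{equation}
Notice that this is affine in $u_t$ and does not involve $\dot u_t$.

A closed surface $F$ in a contact manifold is \emph{convex} if it is transverse to a contact vector field. By \cite{Giroux91}, this holds exactly when $\beta=\alpha|_F$ admits a function $v$ with $D_\beta v>0$. The zero set of $v$ is the dividing set, and it is well defined up to isotopy. Convexity is an open condition.

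We will use the following example. Suppose $\alpha$ is invariant under a free circle action with generator $\partial_x$, and $T$ is an invariant torus. Then $\alpha|_T=k(t)\,dt+H(t)\,dx$. If $H$ has zeros and they are all simple, then $T$ is convex. Indeed, for $v=v(t)$ we have $D_\beta v=(vH'-Hv')\,dt\wedge dx$. So it suffices to take $v=\operatorname{sign}H'$ near the zeros of $H$, and $v/H$ with negative derivative in between.

A \emph{convex collar} is a contact manifold $T^2\times[0,1]$ all of whose levels are convex.

\begin{lemma}\label{lem:collars}
Let $N$ be a compact $3$--manifold bounded by tori. Let $\xi_\tau$, $\tau\in[0,1]$, be a smooth path of contact structures for which $\partial N$ is convex. Then $(N,\xi_0)$ is obtained from $(N,\xi_1)$ by attaching convex collars along the boundary.
\end{lemma}

\begin{proof}
Two stacked convex collars form a convex collar, so by compactness it suffices to treat short paths. Choose a contact vector field for $\xi_0$ that points inward along $\partial N$. Its flow embeds $N$ in its own interior, and the remainder consists of convex collars. The vector field with the same Hamiltonian for $\xi_1$ gives a nearby contact embedding of $(N,\xi_1)$ in itself. Following this by the Gray isotopy from $\xi_1$ to $\xi_0$, we obtain a contact embedding $(N,\xi_1)\to(N,\xi_0)$ close to the first one. The remainder still consists of convex collars, because convexity is open.
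\end{proof}

\subsection{Half-turns}
A \emph{standard collar} of a torus is a one- or two-sided neighborhood with coordinates $(r,\Theta,x)$ in which the torus is $\{r=0\}$ and the contact form is
\begin{equation}\label{eq:collar}
\cos\Theta\,dr+\sin\Theta\,dx .
\end{equation}
Here $(\Theta,x)$ is taken modulo a lattice contained in $2\pi\Z\times\R$. The levels of $r$ are convex, with $v=\cos\Theta$.

The two \emph{half-turns} of the collar are the isotopies
\[
(r,\Theta,x)\mapsto(r,\Theta\pm t\pi,x),\qquad t\in[0,1].
\]
We use the same name for their time one maps, which are contactomorphisms reversing the coorientation. Remembering the isotopy gives each half-turn a preferred lift to any covering space.

Let $Q$ be a pair of pants and let $ST^*Q$ be its space of cooriented contact elements. Coordinates $(r,x)$ near a boundary circle of $Q$ give a standard collar in $ST^*Q$. Give $Q$ a Riemannian metric equal to $dr^2+dx^2$ near the boundary. Rotating the fibers through the angle $\pi$ is then an isotopy from the identity to the antipodal map. It is a half-turn near each boundary torus, and the antipodal map is a coorientation reversing contactomorphism.

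\begin{lemma}\label{lem:extend}
Let $N$ be obtained from $ST^*Q$ by attaching convex collars, and suppose each component of $\partial N$ has a given standard collar. Then there is a smooth isotopy of $N$, from the identity to a coorientation reversing contactomorphism, that is a half-turn near each component of $\partial N$.
\end{lemma}

\begin{proof}
We extend the fiber rotation across one collar $T^2\times[0,1]$, with $t$ the second coordinate. The substitutions
\[
\Theta\mapsto\Theta+\pi,\qquad (r,\Theta)\mapsto(-r,\pi-\Theta),\qquad (\Theta,x)\mapsto(-\Theta,-x)
\]
preserve \eqref{eq:collar} up to sign and take half-turns to half-turns. Using the first two, we may assume that near both ends $dt=dr$ and a global contact form is given by \eqref{eq:collar}.

By a partition of unity in $t$, we find dividing functions $v_t$ that depend smoothly on $t$ and equal $\cos\Theta$ near the ends. Change the product structure so that their zero sets do not depend on $t$. The two end tori are now identified by a diffeomorphism that preserves orientation and the sign of $\cos\Theta$. Such a diffeomorphism can be deformed, keeping these properties, to an affine one. After the third substitution if necessary, we may thus assume that the coordinates at $t=1$ are $(\Theta,x')$ with
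\[
x'=px+q\Theta+\text{const},\qquad p>0,
\]
where $(\Theta,x)$ are the coordinates at $t=0$.

Now consider, on a long interval of values of $r$, the form
\begin{equation}\label{eq:interp}
\cos\Theta\,dr+\sin\Theta\,\bigl(p(r)\,dx+q(r)\,d\Theta\bigr),
\end{equation}
where $(p(r),q(r))$ moves slowly from $(1,0)$ to $(p,q)$. It is a contact form, and all its levels are divided by $\cos\Theta=0$.

Our collar is isomorphic to this one relative to a neighborhood of the ends. This is Giroux's uniqueness lemma \cite[Lemma~2.7]{Giroux00}, whose proof we recall. Since $D_{h\beta}(hv)=h^2D_\beta v$, we can rescale one form so that the two have the same dividing functions $v_t$. Add a large multiple of $v_t\,dt$ to both, cut off in $t$ where they already agree. By \eqref{eq:contact} this is a deformation through contact forms, and so is the linear interpolation between the results. Gray's theorem gives the isomorphism.

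Translation in $\Theta$ extends the fiber rotation over \eqref{eq:interp}, and translation by $\pi$ reverses this form. Near the far end, the isotopy differs from a half-turn by translations in $x'$. We remove them by composing with the flow of a contact vector field that equals $\partial_{x'}$ near that end and is supported nearby.
\end{proof}

\subsection{Walls}

\begin{definition}
A \emph{wall} is a manifold $U=A\times S^1$, where $A$ is a compact annulus, with a contact form $\beta+H\,dx$. Here $x\in S^1$, while $\beta$ and $H$ are defined on $A$. We require the following.
\begin{enumerate}
\item One boundary torus $\Sigma$, called the \emph{outer} one, has a standard collar in which $(r,\Theta)\in[0,\delta)\times S^1$ are coordinates on $A$.
\item The set $H^{-1}(0)$ is a single arc.
\end{enumerate}
\end{definition}

The arc joins the two zeros of $\sin\Theta$ on the outer boundary of $A$, so it cuts off a half-disk. The main technical result of the paper is the following.

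\begin{theorem}\label{thm:wall}
Let $\widehat U$ be a finite cover of a wall, and choose a half-turn of its outer boundary $\Sigma$. There are a homeomorphism $\Phi$ of $\widehat U$ and a relatively open set $O\supset\Sigma$ such that
\begin{enumerate}
\item $\Phi$ is the chosen half-turn near $\Sigma$ and is the identity outside $O$;
\item $\Phi|_O$ is a smooth coorientation reversing contactomorphism of $O$, and the differentials of $\Phi|_O$ and its inverse are bounded on the contact planes;
\item the closure of $O$ misses the inner boundary, and the frontier of $O$ has measure zero.
\end{enumerate}
\end{theorem}

Bounds of this type give Lipschitz estimates, by the following observation.

\begin{lemma}\label{lem:lip}
Let $f$ be a homeomorphism of a connected contact manifold with a metric. Suppose $f$ is the identity outside an open set $O$, and $f|_O$ is a contactomorphism whose differential has norm at most $\Lambda\ge1$ on the contact planes. Then $f$ is $\Lambda$-Lipschitz for the Carnot--Carath\'eodory distance.
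\end{lemma}

\begin{proof}
Take a horizontal curve from $p$ to $q$. If it stays in $O$, then $f$ multiplies its length by at most $\Lambda$. Otherwise, cut it at the first and last points outside $O$. By continuity, the images of the first and last pieces are at most $\Lambda$ times as long as these pieces. The endpoints of the middle piece are fixed by $f$. Hence $d(f(p),f(q))$ is at most $\Lambda$ times the length of the curve.
\end{proof}

\section{A model for the subdivision}\label{S:model}

Here we embed $ST^*Q$, with walls attached to its boundary, in a quotient of $\Heis$. We then stretch it while keeping its local geometry bounded.

\subsection{The block}
Let $B=\mathbb{C}\setminus\{0\}$, with coordinate $\zeta=e^{r+is}$. We will use three disjoint regions
\[
B_0=\{r\le r_-\},\qquad B_1=\{|\zeta|\ge2R\},\qquad B_2=\{|w|\le2\delta\},
\]
where $w$ is a holomorphic coordinate centered at $\zeta=-1$. We write $(r_m,s_m)$ for polar coordinates on $B_m$. They are $(r,s)$ for $m=0,1$, and $(\log|w|,\arg w)$ for $m=2$. Let
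\[
Q=\{r\ge r_--1,\ |\zeta|\le3R\}\setminus\{|w|<\delta\}.
\]
On $B_m$, for $m=1,2$, let $V=-\frac1m\partial_{s_m}$.

\begin{lemma}\label{lem:block}
For suitable $w$, $r_-$, $R$ and $\delta$, there are $1$--forms $\beta_\theta$ on $B$ for $\theta\in S^1$, a constant $c>0$, a function $\chi$ on $B$ and a diffeomorphism $r\mapsto y(r)$ of $\R$ with $y'>0$, which have the following properties.
\begin{enumerate}
\item We have $d\beta_\theta>0$. Outside a compact set, $\beta_\theta=y\,ds$ and $\chi=1$. Also $\beta_0=y\,ds$ on $B_0$, and $y(r_--1)>0$.
\item The form $\alpha_*=\beta_\theta+c\chi\,d\theta$ is a positive contact form on $B\times S^1$. The function $\chi$ vanishes near $Q$, and $(p,\theta)\mapsto[\beta_\theta(p)]$ identifies $Q\times S^1$ with $ST^*Q$.
\item On $B_m\times S^1$ the form $\alpha_*$ is invariant under $\partial_{s_m}-m\partial_\theta$. Its value on this vector field has the form
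\[
H_m=h(r_m)+k(r_m)\cos(\theta+ms_m).
\]
\item For $\theta$ near $0$ there are functions $u_\theta$ on $B$ with $D_{\beta_\theta}u_\theta>0$. They equal $c\chi+\beta_\theta(V)$ on $B_1\cup B_2$, depend only on $r$ on $B_0$, and equal $c-y$ outside a compact set.
\end{enumerate}
\end{lemma}

\begin{proof}
The holomorphic form $d\zeta/\zeta+d\zeta$ has a single zero, at $-1$, and this zero is simple. Choose $w$ so that the form equals $d(w^2)$ near $-1$.

Let $\chi_0(r)$ rise from $0$ to $1$ on $[r_-,r_-+1]$. Let $\chi_1$ be a fixed function of $|\zeta|/R$ that falls from $1$ to $0$ for $R\le|\zeta|\le2R$. Set
\[
\omega=\chi_1\,d\zeta/\zeta+d(\chi_0\zeta),\qquad F=\chi_1\,(r+1)+\chi_0\Re\zeta .
\]
Fix $r_-$ very negative. Then for large $R$ the form $\Re\omega\wedge\Im\omega$ is positive away from $-1$ and comparable to $|\omega|^2$. Here and below, norms are Euclidean and implied constants do not depend on $R$. We have $F=\Re w^2$ near $-1$. The forms $d\omega$ and $dF-\Re\omega$ are supported in $R\le|\zeta|\le2R$, where they are $O(R^{-2})$ and $O(R^{-1}\log R)$ respectively.

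Choose a $1$--form $\gamma$ with $d\gamma>0$ that equals $|\zeta|^2ds$ outside a small disk about $-1$, and is a multiple of $|w|^2d\arg w$ for $|w|\le3\delta$. To obtain it, add an exact form to $|\zeta|^2ds$ so that it agrees with such a multiple to first order at $-1$, and then cut off the difference at a small scale.

Let $P=\{r\ge r_--2,\ |\zeta|\le4R\}$ and $\epsilon=R^{-3/2}$. Near $P$, define
\[
\beta_\theta=\Im(e^{i\theta}\omega)+\epsilon\gamma .
\]
For large $R$ we have $d\beta_\theta>0$, because $R^{-2}\ll\epsilon$. Since $|\gamma|=O(R)|\omega|$ on $P$, we also have
\begin{equation}\label{eq:rotate}
\dot\beta_\theta\wedge\beta_\theta=(1+O(R^{-1/2}))\,\Re\omega\wedge\Im\omega .
\end{equation}
So at each point of $Q$ the covector $\beta_\theta$ turns monotonically, once around. This gives the identification with $ST^*Q$.

On $B_m$ the form $\omega$ is $e^{ims_m}$ times a rotation invariant form. Thus on $B_1\cup B_2$ we have $\dot\beta_\theta+L_V\beta_\theta=0$, and therefore
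\begin{equation}\label{eq:sym}
D_{\beta_\theta}(\beta_\theta(V))=\beta_\theta\wedge L_V\beta_\theta=\dot\beta_\theta\wedge\beta_\theta .
\end{equation}
Let $\chi_2$ be a cutoff that equals $1-\chi_1$ for large $|\zeta|$, equals $1$ on $B_2$, and otherwise vanishes outside $|w|\le3\delta$. Extend $V$ to its support by the same formulas, and put
\[
u=-F+\epsilon\chi_2\gamma(V).
\]
Then $u=\beta_0(V)$ on $B_1\cup B_2$, and $u=-r-1$ on $B_0$. On $P$ we have $u=O(R)$ and $d\beta_0=O(\epsilon)$. Away from $B_2$, both $\beta_0-\Im\omega$ and $du+\Re\omega$ are $O(R^{-1/2})$. Using \eqref{eq:sym} on $B_2$, we obtain
\[
D_{\beta_0}u=(1+O(R^{-1/2}))\,\Re\omega\wedge\Im\omega\quad\text{on }P.
\]
We now fix $R$.

Choose $\chi$ to be $0$ near $Q$, to be $1$ near $-1$, near $\partial P$ and outside $P$, and to depend only on $r_m$ on $B_m$. Near $-1$ we have $D_{\beta_\theta}(c\chi)=c\,d\beta_\theta>0$. Hence for small $c>0$ the inequalities
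\begin{equation}\label{eq:two}
D_{\beta_\theta}(c\chi)+\dot\beta_\theta\wedge\beta_\theta>0,\qquad D_{\beta_0}(u+c\chi)>0
\end{equation}
hold on all of $P$.

Next we extend $\beta_\theta$ to $B$. In a thin shell just outside each boundary circle of $P$, replace it by
\[
(1-\kappa(r))\beta_\theta+\kappa(r)(r\pm b)\,ds .
\]
Here $\kappa$ goes monotonically from $0$ to $1$ as we leave $P$, the constant $b$ is large, and the sign is $+$ at the large circle. The only term of $d\beta_\theta$ involving $\kappa'$ is
\[
\kappa'\,\bigl(r\pm b-\beta_\theta(\partial_s)\bigr)\,dr\wedge ds\ \ge0,
\]
so $d\beta_\theta$ remains positive. In the first inequality of \eqref{eq:two}, the terms not involving $\kappa'$ are bounded, and their sum is positive when $\kappa$ is close to $0$ or $1$. For the other values of $\kappa$, we can make $|\kappa'|$ as large as we wish. So this inequality holds on $B$, and $\alpha_*$ is a contact form by \eqref{eq:contact}.

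Let $y=\beta_0(\partial_s)$ on $B_0$, let $y=r+b$ for large $r$, and interpolate monotonically. Items (1) and (2) now hold. So does (3), by the formula for $\omega$ on $B_m$.

It remains to prove (4). Put $u_0=u+c\chi$ on $P$, and $u_0=c\chi+\beta_0(V)$ on $B_1$. The inequality holds on $B_1$ by \eqref{eq:sym} and the contact condition. For a function of $y$ on $B_0$ we have
\[
D_{\beta_0}u_0=(u_0-y\,\partial_yu_0)\,dy\wedge ds .
\]
Since $y>0$ on $B_0\cap P$, we can extend $u_0$ so that $u_0/y$ has negative derivative for $y>0$, and $u_0=c-y$ for $y$ below some small positive number. Finally, set $u_\theta=u_0+\chi_2(\beta_\theta-\beta_0)(V)$. The inequality persists for $\theta$ near $0$, because nothing depends on $\theta$ outside a compact set.
\end{proof}

\begin{lemma}\label{lem:three}
There are disjoint walls $U_0,U_1,U_2$, with $U_m\subset B_m\times S^1$, that meet $Q\times S^1$ exactly along their outer boundaries. Their standard collars fit with those of $ST^*Q$ to form two-sided standard collars.
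\end{lemma}

\begin{proof}
Near the component of $\partial Q$ in $B_m$ we have $\alpha_*=a_1\,dr_m+a_2\,ds_m$, where $a_1$ and $a_2$ are functions of $r_m$ and $\theta+ms_m$. Taking $\Theta=\arg(a_1+ia_2)$ and $x=s_m$ gives a two-sided standard collar. In it, $\partial_x$ is the vector field $\partial_{s_m}-m\partial_\theta$.

Consider the quotient of $(B_m\setminus\operatorname{int}Q)\times S^1$ by the resulting circle action, omitting the point $w=0$ when $m=2$. It is a half-open annulus with coordinates $(r_m,\theta+ms_m)$. The contact condition makes $0$ a regular value of $H_m$. This function has two zeros on the boundary circle. Near the open end it does not vanish, since there it equals $y$, equals $y-c$, or tends to $-2c$, for $m=0,1,2$ respectively. So the two zeros are joined by an arc in $H_m^{-1}(0)$, and this arc cuts off a half-disk.

No other component of $H_m^{-1}(0)$ lies in the half-disk. If one did, some circle $r_m=\text{const}$ would meet both it and the arc at least twice. By Lemma~\ref{lem:block}(3), the function $H_m$ would vanish identically on that circle, which is impossible. We take $A$ to be a thin regular neighborhood of the union of the boundary circle and the half-disk.
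\end{proof}

\subsection{Stretching the block}
For $L>0$, let $M_L$ be $\R^3$ with the contact form $dZ-Y\,dX$, where $X$ is taken modulo $2\pi$ and $Z$ modulo $L$. We give it the flat Riemannian metric in these coordinates.

\begin{proposition}\label{prop:model}
There is a constant $C$ such that the following holds for every large $L\in2\pi+4\pi\Z$. The interior of the region
\[
\mathcal N=\{|Y|\le C\}\cap\{Y\ge1/C\ \text{ or }\ \operatorname{dist}(Z,L\Z)\le C\}\subset M_L
\]
contains a compact domain $W$ and the disjoint images of contact embeddings $\sigma_m\colon\widehat U_m\to M_L$, $m=1,2$, where $\widehat U_m$ is a finite cover of $U_m$. They have these properties.
\begin{enumerate}
\item The domain $W$ is obtained from $ST^*Q$ by attaching convex collars. Its boundary consists of a torus $T$ and the outer boundaries of the $\sigma_m(\widehat U_m)$. It meets $\sigma_m(\widehat U_m)$ only along that boundary, where the standard collar extends to both sides.
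\item The torus $T$ is isotopic to a level of $Y$, and $W$ and the $\sigma_m(\widehat U_m)$ lie above it. It is isotopic, through convex tori in the interior of $\mathcal N$, to an $X$-invariant torus that meets $\{Y=0\}$ transversely in two circles.
\item The first and second derivatives of the $\sigma_m$ and of their local inverses are bounded by $C$.
\end{enumerate}
Moreover, $(B\times S^1,\ker\alpha_*)$ is contactomorphic to $M_{2\pi}$.
\end{proposition}

\begin{proof}
Fix a smooth function $\vt$ with $0\le\vt'\le1$ that equals $0$ for $z\le-4$ and $2\pi$ for $z\ge4$. We require $\vt'=1$ except where $\vt$ is close to $0$ or $2\pi$. Restrict it to $[-L/2,L/2]$, and extend it by $\vt(z+L)=\vt(z)+2\pi$. Let $\nu=1-\vt'$. On $B\times\R/L\Z$, set
\[
\alpha_L=\beta_{\vt}+\bigl(\vt'c\chi+\nu u_{\vt}\bigr)\,dz .
\]
By \eqref{eq:contact}, the coefficient of $dz$ in $\alpha_L\wedge d\alpha_L$ is
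\begin{equation}\label{eq:convexcomb}
\vt'\bigl(D_{\beta_\vt}(c\chi)+\dot\beta_\vt\wedge\beta_\vt\bigr)+\nu\,D_{\beta_\vt}u_\vt>0 .
\end{equation}
In the \emph{band} $\operatorname{dist}(z,L\Z)>4$, the form is $\beta_0+u_0\,dz$ and does not depend on $z$. Outside the band it does not depend on $L$.

\smallskip
\noindent\emph{The walls.} For $m=1,2$, map $(p,z)\in B_m\times\R/L\Z$ to the point obtained by flowing $(p,\vt(z))$ along $\partial_\theta+V$ for time $z-\vt(z)$. Since $L-2\pi\in4\pi\Z$, this is a well defined finite covering of $B_m\times S^1$. The flow preserves $\alpha_*$, and $\alpha_*(\partial_\theta+V)=c\chi+\beta_\theta(V)$. Hence the covering pulls $\alpha_*$ back to $\alpha_L$. Let $\widehat U_m$ be the preimage of $U_m$. The derivatives of the covering and of its local inverses are bounded independently of $L$.

\smallskip
\noindent\emph{The domain.} Let $W=Q\times\R/L\Z$, and let $T$ be its boundary torus $r=r_--1$. On $W$ we have $\alpha_L=\beta_\vt+\nu u_\vt\,dz$. Keeping $\nu$ fixed, perturb $\vt$ slightly so that $\vt'>0$ everywhere. Then scale $\nu$ down to $0$. By \eqref{eq:convexcomb}, this is a path of contact forms on $W$, and it ends at $ST^*Q$.

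The boundary stays convex along this path. Near $T$ the forms are invariant under $\partial_s$, and their value on $\partial_s$ is
\begin{equation}\label{eq:zeros}
\cos\vt(z)+\epsilon e^{2r}.
\end{equation}
This has two zeros in $z$, both simple. Near the other two tori, the forms are $a_1\,dr_m+a_2\,(ds_m-\nu\,dz/m)$. They give standard collars, with $x=s_m-\frac1m\int\nu\,dz$ and $\Theta=\arg(a_1+ia_2)$. Lemma~\ref{lem:collars} now gives (1), for the moment in $B\times\R/L\Z$.

\smallskip
\noindent\emph{Flattening.} Fix a large constant $M$. We deform $\alpha_L$ by four successive linear interpolations:
\begin{enumerate}
\item[(a)] change the coefficient of $dz$ to $M-\nu y$;
\item[(b)] change $\beta_\vt$ to its average over the rotations in $s$;
\item[(c)] change this average to $y\,ds$;
\item[(d)] change $M$ to $c$.
\end{enumerate}
Every $1$--form $\beta$ occurring on the slices has $d\beta>0$, and equals $y\,ds$ outside a fixed compact set. For $\beta+(M-\nu y)\,dz$, the expression \eqref{eq:contact} is $M\,d\beta$ plus a bounded term supported in that set. So for large $M$, independent of $L$, we have contact forms during (b) and (c). Stage (a) consists of contact forms because \eqref{eq:contact} is affine in $u$, and stage (d) is clear. The final form is
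\[
y\,ds+(c-\nu y)\,dz=c\,(dZ-Y\,dX),
\]
where $X=z-\vt(z)-s$, $Y=y/c$ and $Z=z$. This is $M_L$.

Consider the Gray vector field of the deformation, chosen tangent to the contact planes. For large $|y|$ it is a bounded multiple of $y\partial_y$, so its flow is complete. It does not depend on $z$ in the band, and it does not depend on $L$ outside the band. Thus its flow has bounded displacement and bounded derivatives on bounded ranges of $y$, uniformly in $L$. We transport $W$, $T$ and the $\widehat U_m$ to $M_L$ by this flow. This defines the $\sigma_m$ and proves (3).

During (a) and (b), the forms near $r=r_--1$ remain invariant under $\partial_s$, with the value \eqref{eq:zeros} on it. So this torus remains convex. At each moment of these two stages, transport it to $M_L$ by the remainder of the Gray flow. We obtain an isotopy of convex tori starting at $T$. Since the forms in (c) and (d) are invariant under $\partial_s=-\partial_X$, the last torus is $X$-invariant. It meets $\{Y=0\}$, the zero set of the Hamiltonian of $\partial_X$, transversely in two circles.

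Finally, we check that everything lies in $\mathcal N$. All the sets we transport start in a fixed compact range of positive values of $y$. In the band and over $B_0$, every form in the deformation is $y\,ds+u(y)\,dz$. The Gray vector field of such a family vanishes on $\{y=0\}$. A trajectory that ends far enough from $L\Z$ stays in the band, so it cannot cross $\{y=0\}$. By compactness and invariance in $z$, it ends in $\{Y\ge1/C\}$. This proves (2).

The last assertion follows from the same deformation with $\vt(z)=z$, $\nu=0$ and $L=2\pi$.
\end{proof}

\section{Subdividing a wall}\label{S:subdiv}

In this section we place the model inside an arbitrary wall, at a very small scale. We then show how to prepare a given metric so that the resulting walls have bounded geometry.

\subsection{Flat coordinates and tame metrics}

\begin{lemma}\label{lem:flat}
A wall $U=A\times S^1$ contains an essential invariant torus $S$ in its interior, with the following property. Near $S$ there are coordinates $(x,y,z)$, with $x,z\in S^1$, in which the contact structure is $\ker(dz-y\,dx)$ and the circle action is translation in $x$. In these coordinates
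\[
S=\{y=g(z)\},\qquad g\ge0,\qquad g(0)=0,
\]
and $\Sigma$ lies on the lower side of $S$.
\end{lemma}

\begin{proof}
Choose an essential circle in the interior of $A$ that touches the half-disk at exactly one point. Parametrize it by $z\in S^1$, with the point of contact at $z=0$, and extend $z$ to a map $A\to S^1$. After changing the sign of the contact form if necessary, we have $H\le0$ on the circle.

At $z=0$ the circle is tangent to $H^{-1}(0)$, and the contact condition says that $\beta\wedge dH\ne0$. So $\beta$ does not vanish on its tangent there, and we orient the circle so that this value is positive. Replacing $x$ by $x+jz$ replaces $\beta$ by $\beta-jH\,dz$. For a large integer $j$, the new $\beta$ is positive along the whole circle.

Near the circle we can now redefine $z$ to be a first integral of $\beta$. Then $\beta=k\,dz$ with $k>0$, and we set $y=-H/k$. The contact condition says that $(y,z)$ are coordinates. Near the point of contact the half-disk is $\{y\le0\}$, which gives the last assertion.
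\end{proof}

We write $v=y-g(z)$. Near $S$, the pair $(dx,dv)$ is a coframe of the contact planes.

The contact structure of a wall is trivial as a bundle, since it has the section $\partial_\Theta$ along $\Sigma$. On each wall we fix a framing of it, an auxiliary Riemannian metric, and the coordinates of Lemma~\ref{lem:flat}. We lift all of these to its finite covers. In this section and the next, derivatives and Lipschitz constants refer to the auxiliary Riemannian metrics.

\begin{definition}
A smooth function $G$ with values in $GL_2(\R)$ is \emph{$K$-tame} if
\[
|G|\,|G^{-1}|\le K\qquad\text{and}\qquad|dG|\le K|G| .
\]
A metric on a finite cover of a wall is $K$-tame if its Gram matrix in the fixed framing is.
\end{definition}

This condition ignores constant factors, so it expresses bounded geometry regardless of size. A product of tame functions is tame, with a constant depending only on those of the factors.

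\subsection{The subdivision}
Let $U^{(n)}$ be the quotient of $U$ by the translation of $x$ by $2\pi/n$.

\begin{proposition}\label{prop:subdiv}
There is a universal constant $K_1$ with the following property. Let $U$ be a wall with a chosen half-turn, and let $a\ge1$ and $\delta_1>0$. For some $n$, there are a compact domain $N\subset U^{(n)}$ and contact embeddings $\tau_m\colon\widehat U_m\to U^{(n)}$, $m=1,2$, of finite covers of $U_m$, such that the following hold.
\begin{enumerate}
\item The images of the $\tau_m$ are disjoint and meet $N$ exactly in their outer boundaries. These two tori and $\Sigma$ form $\partial N$.
\item There is an isotopy of $N$ from the identity to a coorientation reversing contactomorphism $\varphi$. Near $\Sigma$ it is the chosen half-turn. Near each of the other two tori, it is a half-turn of a two-sided standard collar extending that of $\tau_m(\widehat U_m)$.
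\item Each $\tau_m$ is $\delta_1$-Lipschitz and has its image in $\{|v|<\delta_1\}$. The matrix of $d\tau_m$ on the contact planes, taken in the framing of $U_m$ and the coframe $(a\,dx,dv)$, is $K_1$-tame.
\end{enumerate}
\end{proposition}

\begin{proof}
We first embed the region $\mathcal N$ of Proposition~\ref{prop:model} near $S$. Let $n$ be large, set $\eta=a/n$, and define functions of $z$ by
\[
\hat g=g+\eta,\qquad\ell=\sqrt{\eta\hat g},\qquad t=\eta/\ell\in(0,1].
\]
The function $\ell=O(\sqrt\eta)$ will be the local scale of the embedding. Define $z(Z)$ and $e(Z)$ by
\[
z'=\hat g\ell/a,\qquad e'=\frac{1-t}{nt},\qquad z(0)=e(0)=0 .
\]
With $D=t+(1-t)Y$, put
\[
E(X,Y,Z)=\Bigl(\frac Xn+e(Z),\ \frac{\hat g\,Y}{D},\ z(Z)\Bigr).
\]
The middle entry equals $z'Y/(1/n+e'Y)$. So $E$ is the lift to slopes of a diffeomorphism of the plane, and it is a contact embedding where $D>0$.

Let $L_0$ be defined by $z(L_0)=2\pi$. It tends to infinity with $n$. We have
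\[
\frac{d\log\ell}{dZ}=-\frac{d\log t}{dZ}=\frac{\ell}{2a}\,\frac{dg}{dz}=O(\sqrt\eta),
\]
and $t=1$ on $L_0\Z$. Hence $t$ tends to $1$ uniformly at bounded distance from $L_0\Z$. For $Y$ in a compact range of positive values, $D$ lies between $1$ and $Y$. So on the regions in which we use $E$, the function $D$ is bounded above and below by positive constants depending only on $C$.

A computation gives
\[
v\circ E=\eta+\ell\,\frac{Y-1}{D}.
\]
It follows that, in the frame $(\partial_X+Y\partial_Z,\partial_Y)$ and the coframe $(a\,dx,dv)$, the matrix of $dE$ is
\begin{equation}\label{eq:matrix}
\begin{pmatrix}\ell D&0\\ Y\,\partial_Z(v\circ E)&\ell D^{-2}\end{pmatrix}
=\ell\left[\begin{pmatrix}D&0\\0&D^{-2}\end{pmatrix}+o(1)\right].
\end{equation}
The error tends to $0$ in $C^1$ as $n\to\infty$. For large $n$, this matrix is therefore tame with a constant that depends only on $C$. Also, $|v\circ E|$ and all first derivatives of $E$ are $O(\sqrt\eta)$.

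Two small corrections make the periods match. Choose $L\in2\pi+4\pi\Z$ with $|L-L_0|\le2\pi$, and precompose $E$ with $(X,Y,Z)\mapsto(X,L_0Y/L,L_0Z/L)$. Then postcompose it with
\[
(x,y,z)\mapsto\Bigl(x+kz,\ \frac y{1+ky},\ z\Bigr),
\]
where $k\in[0,1/n]$ is chosen so that $e(L_0)+2\pi k\in\frac{2\pi}n\Z$. The differentials of both corrections tend to the identity in $C^1$ as $n\to\infty$, so the estimates above persist. We obtain a contact embedding $E\colon\mathcal N\to U^{(n)}$. It takes $X$-translations to $x$-translations and preserves the upward direction.

Set $\tau_m=E\circ\sigma_m$. Then (3) follows from \eqref{eq:matrix} and Proposition~\ref{prop:model}(3), once $n$ is large. Let $N$ be the union of $E(W)$ and the region between $\Sigma$ and $E(T)$. This gives (1).

We claim that the region between $\Sigma$ and $E(T)$ is a convex collar. By Proposition~\ref{prop:model}(2), the torus $E(T)$ is isotopic, through convex tori disjoint from $\Sigma$, to an invariant torus. The latter lies over an essential circle in $A$ that crosses the arc $H^{-1}(0)$ transversely twice. In the annulus between this circle and the outer boundary, $H^{-1}(0)$ consists of two arcs running from one side to the other. Foliate the annulus by circles transverse to them. The tori over these circles are convex, so they form a convex collar. Lemma~\ref{lem:collars} proves the claim.

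Thus $N$ is obtained from $ST^*Q$ by attaching convex collars, and Lemma~\ref{lem:extend} gives the isotopy in (2). If it is the wrong half-turn near $\Sigma$, we replace it by its inverse.
\end{proof}

\subsection{Correcting the metric}
Proposition~\ref{prop:subdiv} produces walls of bounded geometry for the metric $a^2dx^2+dv^2$. If we used it repeatedly as it stands, the distortions would multiply. The next lemma prevents this.

\begin{lemma}\label{lem:corrugate}
Given a wall $U$ and a constant $K$, there are constants $a\ge1$, $\delta_2>0$ and $K_2$ with the following property. For every $K$-tame metric $G$ on a finite cover $\widehat U$, there is a contactomorphism $\Psi$ of $\widehat U$ such that
\begin{enumerate}
\item $\Psi$ is the identity on a neighborhood of $\partial\widehat U$ that is lifted from a fixed neighborhood of $\partial U$;
\item the first and second derivatives of $\Psi^{\pm1}$ are bounded by $K_2$;
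\item on $\{|v|<\delta_2\}$, the two eigenvalues of the Gram matrix of $\Psi^*G$ in the coframe $(a\,dx,dv)$ have ratio at most $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin on the cylinder $S^1\times\R$, with coordinates $(\bar x,\bar v)$. Let $P$ be a constant inner product of determinant $1$, ranging over a compact set. The $P$-length of the curve $\bar v=\mu\sin\bar x$ is an even, strictly convex and unbounded function of $\mu$. So if $a$ is large, there is a unique $\mu>0$ for which this length is $2\pi\sqrt a$, and it depends smoothly on $P$.

Let $k$ be the diffeomorphism of $S^1$ fixing $0$ that reparametrizes the curve at constant speed. The area preserving map
\[
(\bar x,\bar v)\mapsto\bigl(k(\bar x),\ \bar v/k'(\bar x)+\mu\sin k(\bar x)\bigr)
\]
pulls $P$ back to an inner product for which $|\partial_{\bar x}|^2=a$ along $\bar v=0$. Precompose it with the time one map of a Hamiltonian $b(\bar x)\bar v^2/2$, with $b$ chosen to make $\partial_{\bar x}$ and $\partial_{\bar v}$ orthogonal there. The resulting map $\psi_P$ satisfies
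\begin{equation}\label{eq:psi}
\psi_P^*P=a\,d\bar x^2+a^{-1}d\bar v^2\quad\text{along }\bar v=0 .
\end{equation}
It is a composition of two shears and a cotangent lift, each of which is the end of a Hamiltonian isotopy. After cutting off for large $|\bar v|$, we may assume that $\psi_P$ is generated by a compactly supported time-dependent Hamiltonian $h_P$ that depends smoothly on $P$.

Now take the Gram matrix of $G$ along the preimage of $S$, in the coframe $(dx,dv)$, and normalize it to have determinant $1$. Its values lie in a compact set, and its Lipschitz constant is bounded, both in terms of $K$. Mollify it in $(x,z)$ at a fixed small scale and normalize again. We get a function $P(x,z)$ that agrees with it to within one percent as a quadratic form, and whose derivatives are all bounded in terms of $K$.

For a large integer $j$, let $\Psi$ be the time one map of the contact Hamiltonian
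\[
\mathfrak h=j^{-2}\,h_{P(x,z)}(jx,jv).
\]
Its vector field is
\[
-\mathfrak h_y\,\partial_x+(\mathfrak h_x+y\mathfrak h_z)\,\partial_y+(\mathfrak h-y\mathfrak h_y)\,\partial_z .
\]
Use the magnified coordinates $\bar x=jx$, $\bar v=jv$ and $j(z-z_0)$ near a point $(x_0,g(z_0),z_0)$ of $S$. As $j\to\infty$, this vector field converges in $C^1$ to
\[
\bigl(-\partial_{\bar v}h,\ \partial_{\bar x}h,\ -g(z_0)\,\partial_{\bar v}h\bigr),\qquad h=h_{P(x_0,z_0)}.
\]
The convergence is uniform in the point, the cover and $G$. The first two components do not involve the third coordinate. Hence $\Psi$ moves points by $O(1/j)$, and the matrix of $d\Psi$ in the coframe $(dx,dv)$ differs from that of $d\psi_P$ by a uniformly small amount.

By \eqref{eq:psi}, for a large $j$ depending only on $U$ and $K$, the eigenvalue ratio in (3) is at most $3/2$ along $v=0$. With $j$ fixed, (1) and (2) are clear. Together with the tameness of $G$, they extend the estimate to a uniform neighborhood of $v=0$.
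\end{proof}

\section{The iteration}\label{S:iterate}

We now have all the ingredients of the wall theorem.

\begin{proof}[Proof of Theorem~\ref{thm:wall}]
Let $U$ be the wall covered by $\widehat U$. The order in which the constants are chosen matters. First choose $K\ge1$ so that $P^{\mathsf T}GP$ is $K$-tame whenever $P$ is $K_1$-tame and $G$ is $2$-tame.

For each of the three walls $U$, $U_1$ and $U_2$, Lemma~\ref{lem:corrugate} then gives $a$, $\delta_2$ and $K_2$. Apply Proposition~\ref{prop:subdiv} to each of these walls and each of its two half-turns, with this $a$ and a small $\delta_1<\delta_2$. If $\delta_1$ is small enough, two things hold for every $\Psi$ and $G$ in Lemma~\ref{lem:corrugate}. The maps $\Psi\circ\tau_m$, lifted to covers, are $\frac12$-Lipschitz. And the Gram matrix in Lemma~\ref{lem:corrugate}(3), composed with $\tau_m$, is $2$-tame. These six subdivisions are now fixed.

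\smallskip
\noindent\emph{One step.} Suppose we are given a finite cover of one of the three walls, together with a half-turn and a $K$-tame metric $G$. Lift the corresponding subdivision from the quotient by $2\pi/n$ to this cover, lifting $\varphi$ by means of its isotopy. Then apply the contactomorphism $\Psi$ associated with $G$.

We call the image of the lift of $N$ the \emph{cell} of the given wall. It carries the contactomorphism $\Psi\varphi\Psi^{-1}$, which is the given half-turn near the outer boundary. Along the other boundary components of the cell we find finitely many disjoint embedded finite covers of $U_1$ and $U_2$. These are the walls of the next generation. The map on the cell selects a half-turn for each of them. By the choice of $K$, the metric $G$ pulls back to a $K$-tame metric on each of them. So the step can be repeated.

The map on the cell and its inverse have bounded first derivatives. They also move points a bounded distance, because the tracks of the isotopy have bounded length. Since $|d\log|G||\le K$, the values of $|G|$ at a point and at its image are comparable. Consequently the differentials of the map and of its inverse on the contact planes, measured with $G$, are bounded by a constant $\Lambda_0$. This constant depends neither on the cover nor on $G$.

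\smallskip
\noindent\emph{The limit.} Start with $\widehat U$ and the metric for which the framing is orthonormal. By compactness, the statement of the theorem does not depend on this choice. Iterate the step, and let $O$ be the union of the cells of all generations. Define $\Phi$ on each cell to be the map just described, and let it be the identity elsewhere.

Two cells meet only if they belong to consecutive generations, and then they meet along a torus. On both sides of this torus, the maps are the same half-turn of a two-sided standard collar. Thus $O$ is open, and $\Phi|_O$ is a smooth coorientation reversing contactomorphism. The metrics used in all generations are pull-backs of the initial one, so $\Lambda_0$ bounds the differentials in (2).

A wall of generation $j$ is embedded in $\widehat U$ by a $2^{-j}$-Lipschitz map. Hence $\Phi^{\pm1}$ moves points of its cell by $O(2^{-j})$. The cells of generations at most $j$ have compact union, so points of $O$ that converge to a point outside $O$ have generations tending to infinity. It follows that $\Phi^{\pm1}$ is continuous. All cells lie in the first cell or in the walls of the first generation, so the closure of $O$ misses the inner boundary.

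It remains to see that the frontier of $O$ has measure zero. A metric $G$ determines the volume form $|\alpha\wedge d\alpha|$, where $\alpha$ is normalized so that $d\alpha$ is the area form of $G$ on the contact planes. On a wall, the density of this volume is $\det G$ times a fixed positive function. For $K$-tame $G$, it varies by a bounded factor over each lift of a fixed fundamental domain. Each cell contains the lift of a fixed collar of the outer boundary, so it occupies a definite proportion of the volume of its wall. Therefore the total volume of the walls of generation $j$ tends to $0$. The frontier of $O$ is contained in their union for every $j$.
\end{proof}

\section{Maps of the Heisenberg group}\label{S:proofs}

In this section we prove the results stated in the introduction and discuss what remains open.

\subsection{Proofs of the main results}

\begin{lemma}\label{lem:seed}
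There are a nonempty bounded open set $O_0\subset\Heis$, whose frontier has measure zero, and a homeomorphism $f_0$ of $\Heis$ that is the identity outside $O_0$. On $O_0$, the map $f_0$ is a smooth coorientation reversing contactomorphism, and the differentials of $f_0^{\pm1}$ are bounded on the contact planes.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the union of $Q\times S^1$ and the three walls of Lemma~\ref{lem:three}. By Proposition~\ref{prop:model}, it embeds in a region $\{|Y|\le C'\}$ of $M_{2\pi}$. Pass to the $k$-fold cover in the $Z$ direction, and apply $(X,Y,Z)\mapsto(X,Y/k,Z/k)$. We see that a finite cover $\widehat{\mathcal K}$ of $\mathcal K$ embeds in an arbitrarily thin neighborhood of $\{Y=0\}$ in $M_{2\pi}$.

Such a neighborhood embeds in $\Heis$. Indeed, a transverse knot has a neighborhood with the contact form $d\phi+\rho^2d\psi$. The coordinates $X=\phi$, $Y=j-\rho^{-2}$ and $Z=\psi+j\phi$, for a large integer $j$, put this form in the required shape near $\rho^2=1/j$.

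On the part of $\widehat{\mathcal K}$ over $Q\times S^1=ST^*Q$, let $f_0$ be the antipodal map, lifted by means of the fiber rotation. It is a half-turn near each boundary torus. Extend it over the adjacent walls by Theorem~\ref{thm:wall}, and by the identity elsewhere.
\end{proof}

By Lemma~\ref{lem:lip}, the map $f_0$ is $\Lambda$-bi-Lipschitz, where $\Lambda$ is a bound for these differentials.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a compactly supported contactomorphism $g_1$, contact isotopic to the identity, that takes the closed unit ball into $O_0$. Then $f_0\circ g_1$ and $\iota$ are two smooth contact embeddings of this ball, and both reverse the coorientation. By the contact disk theorem and contact isotopy extension \cite[Section~2.6]{Geiges}, there is a compactly supported contactomorphism $g_2$ such that $g_2\circ f_0\circ g_1=\iota$ on the ball. This composition is bi-Lipschitz and has compact support.
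\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:open}]
By the Vitali covering theorem, almost all of $\Omega$ is covered by countably many disjoint images of $\overline{O_0}$ under dilations and left translations. We may take them inside $\Omega$ and of diameter less than $\varepsilon$. Since the frontier of $O_0$ is null, the corresponding images of $O_0$ also cover almost all of $\Omega$.

On each image, let $f$ be the conjugate of $f_0$, and let $f$ be the identity elsewhere. Only finitely many images of diameter greater than a given number meet a bounded set. Hence $f$ is a homeomorphism. Conjugation by dilations and translations does not change the norm of the horizontal differential, so $f$ is $\Lambda$-bi-Lipschitz by Lemma~\ref{lem:lip}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:limit}]
Apply Theorem~\ref{thm:open} with $\Omega=\Heis$ and $\varepsilon=1/k$, and compose the result with $\iota$ to obtain $f_k$. Its horizontal differential has positive determinant and singular values in $[1/\Lambda,\Lambda]$ almost everywhere. This gives the bound on $\mu_k$.

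For the path, let $f$ be the map in Theorem~\ref{thm:main} and let $\delta_s(x,y,z)=(sx,sy,s^2z)$. The maps $\delta_s^{-1}\circ f\circ\delta_s$ all have the same bi-Lipschitz constant. They converge to $\iota$ as $s\to0$ and to the identity as $s\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
The region $|y|<\pi/2$ in $T^3$ is contactomorphic to $M_{2\pi}$, by $Y=\tan y$. It therefore contains the wall $U_0$, whose outer boundary $\Sigma$ is parallel to a level of $y$ and has a two-sided standard collar. In particular, $\Sigma$ does not separate $T^3$.

Cut $T^3$ along $\Sigma$ and reglue it by a half-turn. The result is again a $3$--torus, since the half-turn is isotopic to the identity. It carries a smooth contact structure whose coorientation is reversed along any loop crossing $\Sigma$ once.

Map the original torus to the new one by the homeomorphism $\Phi$ of Theorem~\ref{thm:wall} on $U_0$, and by the identity elsewhere. Near $\Sigma$ this is a smooth contactomorphism. Away from $\Sigma$ it is locally bi-Lipschitz, by the proof of Lemma~\ref{lem:lip}. A locally bi-Lipschitz homeomorphism of compact length spaces is bi-Lipschitz.
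\end{proof}

\subsection{Extensions}
Our argument gives no useful value of $\Lambda$. The map in Theorem~\ref{thm:main} cannot have bi-Lipschitz constant close to $1$, since such maps are close to isometries on every ball \cite{AM}. It would be interesting to know the least dilatation that allows a change of sign.

In the higher Heisenberg groups $\Heis^n$, the Pansu differential of $f$ multiplies the center by a number $\lambda_f$, and the full Jacobian is $\lambda_f^{n+1}$. When $n$ is even, the sign of $\lambda_f$ is therefore the topological degree of a quasiconformal map, and it is constant. For odd $n$ there is no such constraint, but our use of convex tori is special to dimension three.

\begin{question}
Can $\lambda_f$ change sign for a bi-Lipschitz homeomorphism of $\Heis^n$ when $n\ge3$ is odd?
\end{question}

\end{document}
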